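\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\At}{At}
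\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\title[$D$-modules determine the cotangent bundle]{The category of $D$-modules on a smooth quasi-projective variety determines its cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two smooth quasi-projective varieties over $\C$ with equivalent categories of $D$-modules have symplectically isomorphic cotangent bundles. This removes the affineness assumption from a theorem of Tikaradze.
\end{abstract}
\maketitle

\section{Introduction}

All varieties below are separated and irreducible. For a smooth variety $X$ we write $D_X$ for the sheaf of differential operators and $D_X\text{-mod}$ for the abelian category of coherent left $D_X$-modules. The cotangent bundle $T^*X$ carries the Liouville form $\theta$ and the symplectic form $\omega=d\theta$. If $X$ is affine, $D_X\text{-mod}$ is the category of finitely generated modules over the ring $D(X)$. So the isomorphism problem for rings of differential operators has the following global form.

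\begin{problem}
Let $X,Y$ be smooth varieties over $\C$ such that $D_X\text{-mod}$ and $D_Y\text{-mod}$ are equivalent. How are $X$ and $Y$ related?
\end{problem}

For affine curves $X\cong Y$, by work of Makar-Limanov and of Berest and Wilson [\cite{BW}, Theorem 3.3]. Orlov asked the analogous question for derived categories, and Arinkin settled it for abelian varieties (see \cite{F}). The closest result to ours is due to Tikaradze \cite{T}: if $X,Y$ are \emph{affine} and $D(X),D(Y)$ are derived Morita equivalent, then $T^*X\cong T^*Y$ as symplectic varieties. As recalled there, such a derived equivalence is a shift of a Morita equivalence. Hence his theorem is the affine case of our main result.

\begin{theorem}\label{main}
Let $X,Y$ be smooth varieties over $\C$, at least one of which is quasi-projective. If $D_X\text{-mod}$ and $D_Y\text{-mod}$ are equivalent as $\C$-linear categories, then $T^*X\cong T^*Y$ as symplectic varieties.
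\end{theorem}

In particular, $X$ and $Y$ are homotopy equivalent and stably birational, and $X$ is affine if and only if $Y$ is. For a large class of varieties it follows that $X\cong Y$, see Corollary \ref{iso}. Outside the affine case the theorem fails for derived equivalences, and it also fails for twisted $D$-modules, see Remark \ref{sharp}. We do not address the converse, nor the case when neither variety is quasi-projective.

The proof in \cite{T} compares the centers of the two rings modulo $p$. For non-affine varieties the center is too small, and an exact equivalence reduces modulo $p$ only to a derived equivalence. This yields a birational map $T^*X\dashrightarrow T^*Y$ which could be a flop. The main work is to exclude flops. We do so by applying the hard Lefschetz theorem for simple holonomic modules to the kernel of the equivalence.

The use of reduction modulo $p$ goes back to \cite{BK,Ts}. We rely on the $p$-supports of Kontsevich \cite{K} and Bitoun \cite{Bi}, which Dodd \cite{Do} applied to invertible bimodules over the Weyl algebra. The use of point objects follows \cite{BO}. Our treatment of the extra components of a correspondence is modeled on an argument of Huybrechts \cite{Hu} for hyperk\"ahler manifolds.

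\section{$D$-modules in characteristic $p$}

Fix a nonprincipal ultrafilter on the set of primes; ``almost all $p$'' refers to it. Put $\kk=\overline{\mathbb F}_p$, and fix an isomorphism of $\C$ with the ultraproduct of these fields. Every finitely generated subring $S\subset\C$ then comes with homomorphisms $S\to\kk$ for almost all $p$. We enlarge $S$ whenever necessary, keeping it smooth over $\mathbb Z$. Varieties, bounded complexes of coherent $D$-modules and their morphisms have models over $S$. Their reductions are denoted by the subscript $\kk$, which we omit for varieties. By generic freeness, reduction commutes with cohomology sheaves, and a nonzero module or morphism of modules has nonzero reductions. A constructible property holds over $\C$ if and only if it holds for almost all reductions. Conversely, closed subsets of bounded degree, one for each $p$, are the reductions of a single closed subset over $\C$.

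Given a $(D_Y,D_X)$-bimodule $K$ and a left $D_X$-module $M$, we put
$$K*M=Rp_{Y*}(K\otimes^L_{D_X}M),$$
and we use the same notation when $M$ is a bimodule. Twisting by the canonical bundle of $X$, we also view $K$ as a left module on $X\times Y$. Accordingly, $T^*X\times T^*Y$ is given the difference of the two symplectic forms.

Let $W$ be a smooth variety of dimension $N$ over $\kk$, and let $D_W$ be the sheaf of crystalline differential operators. The $p$-linear map $f\mapsto f^p$, $\partial\mapsto\partial^p-\partial^{[p]}$ identifies the functions on $T^*W$ with the center of $D_W$. In this way $D_W$ becomes an Azumaya algebra of rank $p^{2N}$ on $T^*W$ [\cite{BMR}, Theorem 2.2.3]. All supports in characteristic $p$ are taken in $T^*W$. \'Etale locally $D_W=\End(E)$, and a coherent module is $M=E\otimes\mathcal M$. We write $[M]$ for the support cycle of $\mathcal M$. Thus the cycle of $M$ as a sheaf on $T^*W$ is $p^N[M]$.

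\begin{lemma}[Bitoun]\label{cycle}
Let $M$ be a holonomic module on a smooth complex variety $W$. There is an effective Lagrangian cycle $[M]$ on $T^*W$ whose reduction is $[M_\kk]$ for almost all $p$.
\end{lemma}

\begin{proof}
The support of $M_\kk$ is Lagrangian by the main theorem of \cite{Bi}. We recall from \cite{Bi} why its degrees and multiplicities are bounded. Embedding an affine chart into $\mathbb A^r$ and taking the direct image, we may assume $W=\mathbb A^r$. A good Bernstein filtration on $M$ has Hilbert polynomial $aj^r/r!+\cdots$, and so does its reduction. The terms of index divisible by $p$ form a good filtration over the center. Hence $[M_\kk]$ has degree $a$.
\end{proof}

Let $HH^*(D_W)$ be the Ext algebra of the bimodule $D_W$, and let $\TT$ be the tangent sheaf of $T^*W$. Since $D_W$ is Azumaya, there is a local-to-global spectral sequence
\begin{equation}\label{ss}
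H^a(T^*W,\wedge^b\TT)\Longrightarrow HH^{a+b}(D_W).
\end{equation}
For $b=1$, a local derivation of $D_W$ corresponds to its restriction to the center. Deforming a module along a derivation gives a map $e:\TT\to\sExt^1(M,M)$.

For a closed $1$-form $\eta$ on $W$, let $\delta_\eta$ be the derivation of $D_W$ which kills functions and sends $\partial$ to $\eta(\partial)$. On the center it acts as the fiberwise translation by $-C\eta$, where $C$ is the Cartier operator.

For a line bundle $L$ on $W$, the class $c_1(L)\in H^2_{dR}(W)=\Ext^2(\OO_W,\OO_W)$ acts on any module $M$ by tensoring. This action is defined over any base and commutes with inverse images. The resulting class in $\Ext^2(M,M)$ vanishes locally. Since $C(d\log f)=d\log f$, its image in $H^1(\sExt^1(M,M))$ is
\begin{equation}\label{symbol}
e(w_L),\qquad\text{where } w_L\ctr\omega=\pm c_1(L)\in H^1(T^*W,\Omega^1).
\end{equation}

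\begin{lemma}\label{euler}
If $W$ lifts modulo $p^2$, then the Euler vector field on $T^*W$ is the image of a class in $HH^1(D_W)$.
\end{lemma}

\begin{proof}
Let $W^{(1)}$ be the Frobenius twist. By the proof of [\cite{DI}, Th\'eor\`eme 2.1], there are an open cover $\{W_a\}$ and $\OO_{W^{(1)}}$-linear maps $\zeta_a$, $h_{ab}$ from $\Omega^1_{W^{(1)}}$ to closed $1$-forms, respectively functions, with
$$C\zeta_a=\mathrm{id},\qquad \zeta_b-\zeta_a=dh_{ab},\qquad h_{ab}+h_{bc}=h_{ac}.$$
Write the Liouville form of $T^*W^{(1)}$ locally as $\sum\xi_i\,dx_i$, with $\xi_i$ central in $D_W$. The derivation $\delta_a=\sum\xi_i\delta_{\zeta_a(dx_i)}$ is independent of the coordinates, and it restricts to minus the Euler field. Moreover $\delta_a-\delta_b=\ad\sum\xi_ih_{ab}(dx_i)$, and these sums form a cocycle. So the local self-extensions of $D_W$ defined by the $\delta_a$ glue.
\end{proof}

The next lemma is a local form of the semiregularity map of Buchweitz and Flenner \cite{BF}. We write $[M]$ also for the cycle class in the local cohomology sheaf $\HH^N_\Lambda(\Omega^N)$.

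\begin{lemma}\label{trace}
Let $p>N$, and let $M$ be a coherent $D_W$-module with Lagrangian support $\Lambda$. There is a morphism of sheaves $\tau:\sExt^1(M,M)\to\HH^N_\Lambda(\Omega^{N+1})$ such that $\tau(e(w))=(w\ctr\omega)\wedge[M]$ for all $w\in\TT$.
\end{lemma}

\begin{proof}
The construction will be local and invariant under isomorphisms of $\mathcal M$. So by \'etale descent we may replace $M$ by $\mathcal M$. Differentiating the matrices of a local free resolution gives the Atiyah class $\At\in\sExt^1(\mathcal M,\mathcal M)\otimes\Omega^1$, and $w\ctr\At=\pm e(w)$. The complex $R\HH om(\mathcal M,\mathcal M)$ is supported on $\Lambda$, so the trace induces $\tr:\sExt^N(\mathcal M,\mathcal M)\to\HH^N_\Lambda(\OO)$. We have
$$\tr(\At^N)=\pm N!\,[M],\qquad \omega\wedge[M]=0.$$
Both identities can be checked at the generic points of $\Lambda$. There the first reduces by additivity to the case of a Koszul complex, and the second says that $\Lambda$ is isotropic. Contract them with $w$. By cyclicity of the trace,
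$$\tr(e(w)\At^{N-1})=\pm(N-1)!\,w\ctr[M],\qquad \omega\wedge(w\ctr[M])=-(w\ctr\omega)\wedge[M].$$
So we can take $\tau(x)=\pm\,\omega\wedge\tr(x\At^{N-1})/(N-1)!$.
\end{proof}

\section{Auxiliary results}

From now on $F:D_X\text{-mod}\to D_Y\text{-mod}$ is a $\C$-linear equivalence, and $H$ is an ample line bundle on $Y$. Put $T=T^*X$ and $T'=T^*Y$, with symplectic forms $\omega,\omega'$, and let $p_1,p_2$ be the projections of $T\times T'$. We identify $X,Y$ with the zero sections, and line bundles on them with line bundles on $T,T'$. The group $\C^*$ acts on $T$ by scaling. This section is devoted to the following result.

\begin{prop}\label{key}
There is a symplectic birational map $g:T\dashrightarrow T'$ with the following properties. Its graph is proper over $T$ and over $T'$. It is equivariant for some action of $\C^*$ on $T'$. It is an open immersion on $T^*X^0$ for some dense open subset $X^0\subset X$.
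\end{prop}

We begin with the kernel of $F$.

\begin{lemma}\label{kernel}
We have $\dim X=\dim Y=:n$. The functors $F,F^{-1}$ are given by convolution with mutually dual holonomic bimodules $K,K'$, and the following hold.
\begin{enumerate}
\item For every smooth variety $V$, convolution with $K$ is an exact equivalence from quasi-coherent $D$-modules on $X\times V$ to those on $Y\times V$.
\item Convolution with suitable models $K_S,K'_S$ preserves bounded coherent complexes, and $K'_S*K_S\cong D_{X_S}$, $K_S*K'_S\cong D_{Y_S}$.
\item The support of $K_\kk$ is proper over $T$ and over $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $F$ to quasi-coherent modules. For an affine open subset $j:U\to X$, the functor $Fj_*$ is exact and commutes with direct sums. So it is the tensor product with $K(U)=F(j_*D_U)$. The $K(U)$ glue to a quasi-coherent bimodule $K$, and the \v Cech resolution shows that $F(M)=K*M$. Define $K'$ in the same way from $F^{-1}$. For affine $V$, applying $F$ to modules with a commuting action of $D(V)$ gives (1). The general case follows by gluing. In particular $K'*K\cong D_X$ and $K*K'\cong D_Y$.

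Choose a smooth completion $\bar X$ of $X$ whose boundary is a divisor, and let $\bar K$ be the direct image of $K$ on $\bar X\times Y$. For every perfect complex $G$ on $\bar X$, the complex
\begin{equation}\label{induced}
Rp_{Y*}(\bar K\otimes^L_{\OO_{\bar X}}G)=K*(D_X\otimes_{\OO_X} G|_X)
\end{equation}
is coherent over $D_Y$. The structure sheaf of the diagonal of $\bar X$ lies in the thick subcategory generated by external products of perfect complexes [\cite{BV}, Section 3]. Hence $\bar K$ lies in the thick subcategory generated by external products of perfect complexes with coherent $D_Y$-modules. Thus $\bar K$ is coherent over $\OO_{\bar X}\boxtimes D_Y$. In particular it is a coherent bimodule.

Choose a model $\bar K_S$. After enlarging $S$, it is coherent over $\OO_{\bar X}\boxtimes D_Y$, since this amounts to finitely many relations. Local equations of the boundary act bijectively on $\bar K$. Their kernels and cokernels on $\bar K_S$ are coherent, so they vanish after enlarging $S$. Therefore \eqref{induced} holds over $S$, and its left side is coherent because $\bar X_S$ is proper. Locally on $V$, the modules $(D_X\otimes G|_X)\boxtimes D_V$ generate the bounded coherent complexes on $X\times V$. So convolution with $K_S$ preserves such complexes, and the same is true for $K'_S$. The isomorphisms $K'*K\cong D_X$ and $K*K'\cong D_Y$ now descend to some $S$, which proves (2). Also, the support of $\bar K_\kk$ is finite over $\bar X\times T'$ and misses the boundary. So the support of $K_\kk$ is proper over $T'$. Likewise the support of $K'_\kk$ is proper over $T$.

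Finally, let $U\subset X$ and $V\subset Y$ be affine open subsets, and put $n=\dim X$. Write $D(U)^e=D(U)\otimes D(U)^{op}$. Applying the equivalence $K'*-$ from (1), we get
$$R\Hom\big(K(U\times V),D(V)\otimes D(U)\big)\cong R\Hom_{D(U)^e}\big(D(U),K'(U\times V)\otimes D(U)\big).$$
The diagonal bimodule is holonomic and self-dual, so the right side is $K'(U\times V)[-2n]$. Thus
$$R\HH om(K,D_Y\boxtimes D_X^{op})\cong K'[-2n].$$
The symmetric statement and biduality give $\dim Y=n$, and then $K$ is holonomic with dual $K'$. The duality persists modulo almost all $p$. So $K_\kk$ is Cohen--Macaulay and $[K_\kk]=[K'_\kk]$, which proves (3).
\end{proof}

Write $[K]=\sum m_i\Lambda_i$ as in Lemma \ref{cycle}, and put $\Lambda=\bigcup\Lambda_i\subset T\times T'$. This is a Lagrangian correspondence, proper over both factors. By Lemma \ref{kernel}(2), convolution with $K_\kk$ is a derived equivalence, but it need not be exact.

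Let $I$ be the set of $i$ for which $Z_i=p_1(\Lambda_i)$ is a divisor. For $i\in I$, the general fiber of $\Lambda_i\to Z_i$ is a complete curve $\ell_i'\subset T'$. Define $I'$, the divisors $Z'_i\subset T'$ and the curves $\ell_i\subset T$ symmetrically.

\begin{lemma}\label{corr}
\begin{enumerate}
\item Both projections of $\Lambda$ are surjective with connected fibers. Over suitable dense open subsets of $T$ and $T'$, the cycle $[K]$ is the graph of a symplectic isomorphism $g$, and $K_\kk$ is an invertible bimodule. The birational map $g$ is an isomorphism in codimension one.
\item There is an action of $\C^*$ on $T'$ such that $\Lambda$ is invariant under the diagonal action.
\item For divisors $D$ on $T$ and $D'$ on $T'$, put
$$\Lambda_*D=g_*D+\sum_{i\in I'}m_i(D\cdot\ell_i)Z_i',\qquad \Lambda^*D'=g^*D'+\sum_{i\in I}m_i(D'\cdot\ell'_i)Z_i,$$
where $g_*,g^*$ are strict transforms. Then $\Lambda_*\Lambda^*D'=D'$ as divisors.
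\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work over $\kk$, and let $P_q$ be the simple module at a point $q\in T$. The complex $K_\kk*P_q$ is supported exactly on the fiber of $\Lambda$ over $q$, and its endomorphism ring is $\kk$. So this fiber is nonempty and connected. Let $T^\circ$ be the dense open set over which $\Lambda$ is finite. The Cohen--Macaulay sheaf $K_\kk$ is locally free over $T^\circ$. So for $q\in T^\circ$ the complex $K_\kk*P_q$ is a module of finite length with only scalar endomorphisms. It is therefore a simple module $P_{q'}$. Thus $K_\kk$ has rank $p^{2n}$ over $T^\circ$, which means that $[K]$ has degree one over $T$. Since $K'_\kk*P_{q'}=P_q$, the fiber over $q'$ is the single point $q$. By symmetry we get an isomorphism $g$ of open subsets, over which $K_\kk$ and $K'_\kk$ are mutually inverse bimodules. The assertions about $\Lambda$ pass to $\C$.

The map $g$ is symplectic because its graph $\Gamma$ is Lagrangian. On a resolution of $\Gamma$, the exceptional divisors of either projection are the components of the zero divisor of $p_1^*\omega^n=p_2^*\omega'^n$. So $g$ is an isomorphism in codimension one.

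(2) Convolution gives isomorphisms
$$HH^1(D_{X_\kk})\cong\Ext^1(K_\kk,K_\kk)\cong HH^1(D_{Y_\kk}).$$
Let $v$ be the Euler field of $T$. Applying these isomorphisms to the class from Lemma \ref{euler}, we get a vector field $v'$ on $T'$ with $e(v,v')=0$ in $\sExt^1(K_\kk,K_\kk)$. For $p>m_i$, Lemma \ref{trace} shows that the $1$-form $v'\ctr\omega'-v\ctr\omega$ vanishes on $\Lambda_i$. Equivalently, $(v,v')$ is tangent to $\Lambda_i$. In particular $v'=g_*v$. So over $\C$ the field $v'=g_*v$ is regular, and $(v,v')$ is tangent to $\Lambda$.

Since $v$ is complete and $\Lambda$ is proper over $T$, the flow of $(v,v')$ on $\Lambda$ exists for all times. Hence $v'$ is complete. Its flow is a holomorphic action of $\C^*$ given generically by $q'\mapsto g(t\,g^{-1}(q'))$, so it is algebraic.

(3) We may work over $\kk$. Let $\FF$ be a bounded coherent complex of $D_X$-modules which vanishes at the generic point of $T$. Let $\dv\FF$ be its divisor, given by the alternating sums of lengths over the local rings of $T$. We claim that
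$$\dv(K_\kk*\FF)=\Lambda_*\dv\FF.$$
Localize at the generic point of a prime divisor $Z'\subset T'$. Then $\Lambda$ becomes the union of the spectrum of a discrete valuation ring, coming from $\Gamma$, and the complete curves $\ell_i$ with $Z_i'=Z'$. The coefficient of $Z'$ on the left is $\chi(K_\kk\otimes^L_{D_X}\FF)$, computed by lengths. Now
$$K_\kk\otimes^L_{\OO_T}\FF\cong(K_\kk\otimes^L_{D_X}\FF)\otimes_{\OO_T}D_X,$$
and the self-dual bundle $D_X$ has degree zero on complete curves. So this coefficient equals $p^{-2n}\chi(K_\kk\otimes^L_{\OO_T}\FF)$. In the Grothendieck group, $K_\kk$ equals $p^{2n}(\OO_\Gamma+\sum m_i\OO_{\ell_i})$ plus classes of closed points. As $\FF$ has rank zero, closed points contribute $0$, and $\OO_{\ell_i}$ contributes $\dv\FF\cdot\ell_i$ by Riemann--Roch. The sheaf $\OO_\Gamma$ contributes the coefficient of $Z'$ in $g_*\dv\FF$. This proves the claim.

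The same holds for $K'_\kk$ and $\Lambda^*$. It remains to apply both statements to the module $D_Y\otimes_{\OO_{T'}}\OO_{D'}$, for $D'$ effective.
\end{proof}

Let $\LL$ be the line bundle on $X$ whose class on $T$ is
$$\Lambda^*H=p_{1*}([K]\cdot p_2^*H).$$
Our aim is to show that $\LL$ is nonnegative on the curves contracted by $\Lambda\to T'$.

Let $f:C\to X$ be a morphism from a smooth complete curve. Put $K_C=Lf^*K=K*D_{X\leftarrow C}$, a holonomic module on $C\times Y$. By Lemma \ref{kernel}(2) it has a coherent model, and its formation commutes with reduction.

\begin{lemma}\label{chern}
The class $c_1(f^*\LL^{-1}\boxtimes H)$ acts by zero on $(K_C)_\kk$.
\end{lemma}

\begin{proof}
Work over $\kk$. The action of $c=c_1(\LL^{-1}\boxtimes H)$ on $K_\kk$ has the form $K_\kk*\alpha$ for a unique $\alpha\in HH^2(D_X)$. The map $\alpha\mapsto K_\kk*\alpha$ is local on $T$, so it is compatible with the local-to-global spectral sequences. The action of $c$ vanishes locally, and $K_\kk$ is an invertible bimodule over a dense open set. Hence the image of $\alpha$ in $H^0(T,\wedge^2\TT)$ is zero. So by \eqref{ss}, $\alpha$ defines a class $u\in H^1(T,\TT)$. Moreover $e(u,0)$ is the image of $c$ in $H^1(\sExt^1(K_\kk,K_\kk))$. By \eqref{symbol} and Lemma \ref{trace},
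$$p_1^*(u\ctr\omega)\cup[K]=\pm\,c\cup[K]\qquad\text{in } H^{2n+1}_\Lambda(T\times T',\Omega^{2n+1}).$$
Hodge cohomology with supports has proper push-forwards, which satisfy the projection formula and are compatible with cycle classes [\cite{CR}, Sections 1--3]. Pushing forward to $T$ gives
$$u\ctr\omega=\pm\big(c_1(\Lambda^*H)-c_1(\LL)\big)=0.$$
Therefore $\alpha$ comes from $H^2(T,\OO_T)$.

It follows that $\alpha$ acts on the bimodule $D_{X\leftarrow C}$ through $H^2$ of its sheaf of endomorphisms. The support of this sheaf is affine over $C$, so this $H^2$ vanishes. Thus $c$ acts on $(K_C)_\kk$ by $K_\kk*\alpha*D_{X\leftarrow C}=0$.
\end{proof}

We will use the following observation twice.
\begin{itemize}
\item[$(\dagger)$] An irreducible closed Lagrangian subvariety of $T\times T^*V$ which is proper over $T^*V$ dominates $X$.
\end{itemize}
Indeed, otherwise there is a local function $h$ on $X$ which vanishes on its image, with $dh\ne0$ at a general point of the image. The Hamiltonian flow of $h$ is the translation by multiples of $dh$, and it preserves the subvariety. So some fiber over $T^*V$ contains a closed affine line, which is impossible.

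Given a smooth morphism $\pi:X^0\to B$ with $X^0\subset X$ open, we write $X_b$ for its fibers. For $\eta\in T^*_bB$ we write $X_\eta\subset T$ for the graph of $\pi^*\eta$ over $X_b$. Similar notation is used for $Y$.

\begin{lemma}\label{fibration}
There are dense open subsets $X^0\subset X$, $Y^0\subset Y$ and smooth proper morphisms $\pi:X^0\to B$, $\pi':Y^0\to B'$ onto smooth affine varieties, with the following properties.
\begin{enumerate}
\item If a fiber of $\Lambda\to T'$ meets $T|_{X_b}$, then it is contained in $T|_{X_b}$.
\item Let $\KK$ be the $D$-module direct image of $K|_{X\times Y^0}$ on $X\times B'$, and let $\Sigma\subset T\times T^*B'$ be the union of the supports of the cycles $[\HH^j\KK]$. Then $\Sigma|_{X^0}$ is a union of sets of the form $X_\eta\times\{\eta'\}$, and it maps onto $X^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\subset T\times T$ be the set of pairs of points lying in a common fiber of $\Lambda\to T'$. This relation is closed, reflexive and symmetric. It is proper over $T$ with connected fibers, and it is $\C^*$-invariant by Lemma \ref{corr}. By a \emph{class} we mean a class of the equivalence relation generated by $R$. Classes in $T'$ are defined in the same way, and $\Lambda$ induces a bijection between the classes in $T$ and those in $T'$.

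The form $\theta$ vanishes on every irreducible subvariety $Q$ of a class. Indeed, $\theta=v\ctr\omega$ agrees with $v'\ctr\omega'$ on $\Lambda$, hence on every smooth variety mapping to $\Lambda$. Since $\C$ is uncountable, $Q$ is dominated by a smooth variety of $R$-chains of fixed length with a fixed initial point. On it the pullbacks of $\theta$ from the two ends agree, and one of them is zero.

For $x\in X$ the set $R(x)$ is compact and $\C^*$-invariant, so it lies in $X$. Thus $R$ restricts to a relation on $X$, proper over $X$ with connected fibers. We now use a theorem of Campana and Koll\'ar (\cite{Ca}, [\cite{Ko}, Theorem IV.4.16]). It says that, for a proper family of connected closed subsets of a normal complete variety, there are a dense open subset and a proper morphism on it whose fibers are classes of the equivalence relation generated by the family. Take the closure of $R|_X$ in $\bar X\times\bar X$, and apply the theorem to the connected components of its fibers over $\bar X$. Each of these lies either in $X$ or in the boundary. After shrinking the base we obtain a smooth proper morphism $\pi:X^0\to B$ whose fibers are classes. Construct $\pi'$ symmetrically, using the scaling action on $T'$. Let $d,d'$ be the dimensions of the fibers.

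If $(q_1,q_2)\in R$, then scaling to zero shows that their images in $X$ are related by $R$. So every class which meets $T|_{X_b}$ lies in $T|_{X_b}$. This proves (1). It also shows that $T^0=T^*X^0$ is a union of classes, and that the corresponding subset $T''\subset T'$ is open.

Next we show that each $X_\eta$ is a class. A function $h\in\OO(B)$ is constant on the fibers of $\Lambda\to T'$ over $T''$. So it descends to a continuous rational, hence regular, function $h'$ on $T''$. Since $h-h'$ vanishes on the Lagrangian $\Lambda|_{T^0}$, its Hamiltonian field is tangent to it. As in Lemma \ref{corr}(2), this field is complete. So translation by $\pi^*dh$ permutes the classes in $T^0$, and $X_\eta$ is a translate of the class $X_b$. In the same way each $Y_{\eta'}$ is a class.

The complex $\KK=D_{B'\leftarrow Y^0}*K$ has holonomic cohomology. It commutes with reduction, since $\pi'$ is proper. The derived fiber of $\KK_\kk$ at a point $\eta'\in T^*B'$ is the convolution of $K_\kk$ with a nonzero complex supported on $Y_{\eta'}$. So it is nonzero, and it is supported on the compact class corresponding to $Y_{\eta'}$. Hence $\Sigma$ is nonempty and proper over $T^*B'$, and each of its fibers lies in one class.

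As $\Sigma$ is Lagrangian, of pure dimension $2n-d'$, every component $Q$ of a fiber has dimension at least $d'$. By $(\dagger)$ some such $Q$ meets $T^0$. Any $Q$ meeting $T^0$ maps finitely to some $X_b$, so $d'\le d$. By symmetry $d'=d$, and $Q\to X_b$ is surjective and generically \'etale. Since $\theta|_Q=0$, the points of $Q$ are covectors which annihilate the tangent spaces of $X_b$. Thus $Q$ is a complete subvariety of $X_b\times T^*_bB$, that is, $Q=X_\eta$ for some $\eta$. Finally, $\Sigma$ dominates $X$ by $(\dagger)$, so it maps onto $X^0$ after shrinking $B$.
\end{proof}

Now we recall Mochizuki's hard Lefschetz theorem [\cite{Mo}, Section 19.4]. Let $\rho$ be a projective morphism of smooth complex varieties, $L$ a relatively ample line bundle, and $M$ a semisimple holonomic module. Then
$$c_1(L)^j:\HH^{-j}\rho_*M\longrightarrow\HH^j\rho_*M$$
is an isomorphism for all $j\ge0$. Here $\rho_*$ is the $D$-module direct image. The statement for non-complete varieties follows from the complete case by taking minimal extensions.

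\begin{lemma}\label{nef}
The line bundle $\LL$ has nonnegative degree on every curve contained in a fiber of $\pi$.
\end{lemma}

\begin{proof}
Suppose that $f:C\to X_b$ is the normalization of a curve with $\deg f^*\LL<0$. Then $L=f^*\LL^{-1}\boxtimes H$ is ample on $C\times Y$. Let $\EE$ be an irreducible flat bundle on $C$. The bimodule $D_{X\leftarrow C}\otimes\EE^\vee$ is the direct image of $\EE^\vee$ under the graph embedding, so it is simple. By Lemma \ref{kernel}(1), the module $K_C\otimes\EE^\vee$ is simple as well.

Consider the projective morphism $\rho:C\times Y^0\to B'$. Direct image under $\rho$ commutes with reduction. So by Lemma \ref{chern}, the maps induced by $c_1(L)$ on the modules $\HH^j\rho_*(K_C\otimes\EE^\vee)$ vanish modulo almost all $p$. Hence they vanish, and hard Lefschetz gives
\begin{equation}\label{conc}
\HH^j\rho_*(K_C\otimes\EE^\vee)=0\qquad\text{for all } j\neq0.
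\end{equation}
We will find $\EE$ for which this fails.

Let $\KK_C=Lf^*\KK$ be the direct image of $K_C$ on $C\times B'$. The support of the transfer bimodule $D_{X\leftarrow C}$ is the correspondence given by pulling back covectors along $f$. So by Lemma \ref{fibration}(2), the support of $(\KK_C)_\kk$ lies over the zero section of $T^*C$. By the same lemma and Nakayama's lemma, it is nonempty. Let $j$ be minimal with $M=\HH^j\KK_C\ne0$. Hard Lefschetz for $C\times Y^0\to C\times B'$ shows that $j\le0$.

After shrinking $B'$, the support of $M$ in $C\times B'$ maps onto a smooth closed subvariety $B''\subset B'$. By Kashiwara's theorem, $M$ is the direct image of a holonomic module $M'$ on $C\times B''$. Shrink $B''$ so that, by generic smoothness, the characteristic variety of $M'$ contains no nonzero covector pulled back from $B''$. Then $M'$ and its model are coherent over $D_C\boxtimes\OO_{B''}$. The central elements $\partial^p-\partial^{[p]}$ of $D_C$ act nilpotently on $M'_\kk$. So $M'_\kk$ is $\OO$-coherent. The associated graded of a good filtration commutes with reduction, so $M'$ is $\OO$-coherent too. Thus $M'$ is a nonzero flat bundle.

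Pick $b''\in B''$ and an irreducible flat subbundle $\EE\subset M'|_{C\times b''}$. The cohomology in degree $-1$ of the direct image of $M'\otimes\EE^\vee$ on $B''$ is a flat bundle with fiber $\Hom(\EE,M'|_{C\times b''})\neq0$. By minimality of $j$, it follows that $\HH^{j-1}\rho_*(K_C\otimes\EE^\vee)\ne0$. Since $j-1<0$, this contradicts \eqref{conc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{corr}, it remains to show that $g$ is an open immersion on $T^0=T^*X^0$.

Apply Lemma \ref{corr}(3) to a divisor $D'$ in the class of $H$. Since $g_*g^*D'=D'$, we get an equality of divisors
$$\sum_{i\in I}m_i(H\cdot\ell_i')\,g_*Z_i+\sum_{i\in I'}m_i(\LL\cdot\ell_i)\,Z_i'=0.$$
Complete curves in $T'$ map finitely to $Y$, so $H\cdot\ell'_i>0$. By $(\dagger)$, each $\Lambda_i$ dominates $X$. So by Lemma \ref{fibration}(1) the curve $\ell_i$ lies over a fiber of $\pi$, and $\LL\cdot\ell_i\ge0$ by Lemma \ref{nef}. As $g_*Z_i\ne0$, we conclude that $I$ is empty. Hence $\LL=g^*H$.

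Let $\tilde\Gamma$ be a resolution of the part of the graph of $g$ lying over $T^0$. It is proper and birational over $T^0$ and over the corresponding open set $T''\subset T'$. We have $p_1^*\LL=p_2^*H+E$, where the divisor $E$ is exceptional for both projections. The divisor $-E$ is $p_1$-nef, because $H$ is ample. The divisor $E$ is $p_2$-nef, by Lemmas \ref{fibration}(1) and \ref{nef}. The negativity lemma [\cite{KM}, Lemma 3.39] gives both $E\ge0$ and $E\le0$. So $E=0$, and $p_2$ contracts the fibers of $p_1$. Therefore $g$ is a morphism on $T^0$. It is symplectic, hence \'etale, and it is birational. So it is an open immersion.
\end{proof}

\section{Proof of the main result}

The remaining step is purely geometric.

\begin{lemma}\label{extend}
Let $T=T^*X$ and let $T'$ be a smooth quasi-projective symplectic variety. A symplectic birational map $g:T\dashrightarrow T'$ with the properties listed in Proposition \ref{key} is an isomorphism.
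\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph of $g$, and let $X'$ be the component of the fixed locus in $T'$ containing $g(X^0)$. It is smooth of dimension $n$, and all its normal weights equal $1$. By \cite{BB}, the points whose limit as $t\to0$ lies in $X'$ form an open subset, which is a vector bundle over $X'$ with the scaling action. The symplectic form has weight $1$. So its contraction with the generator of the action identifies this bundle with $T^*X'$. Then $g$ is equivariant and preserves Liouville forms, so it is the cotangent lift of a birational map $\sigma:X\dashrightarrow X'$. The graph of $\sigma$ is closed in $\Gamma$, hence proper over $X$ and over $X'$.

First we show that $\sigma$ is a morphism. Let $a:\tilde X\to X$ and $b:\tilde X\to X'$ be a resolution of its graph. For a local function $h$ on $X'$, view $d(h\circ b)$ as a rational section of $a^*\Omega^1_X$. At a general point $x$, the pair $(d(h\circ b)_x,dh_{b(x)})$ lies in $\Gamma$. Since $\Gamma$ is proper over $T'$, the section is locally bounded, hence regular. So $h\circ b$ is locally constant on the fibers of $a$. These fibers are connected, so $b$ factors through $a$.

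Next we show that $T'=T^*X'$. Otherwise, choose $q_j\in T^*X'$ converging to a point outside $T^*X'$. The closure $Q\subset T'$ of the set $\{tq_j:j\ge1,\ |t|\le1\}$ is compact. Indeed, the analogous statement is clear in $T$, and $\Gamma$ is invariant and proper over both factors. In particular the base points of the $q_j$ stay in the compact set $Q\cap X'$. So $\|q_j\|\to\infty$ for any Hermitian metric on $T^*X'$. A subsequence of $q_j/\|q_j\|$ converges to a nonzero covector $\xi\in T^*_{x'}X'$, and $\C\xi\subset Q$.

The set of points of $T$ related to $\C\xi$ by $\Gamma$ is invariant and relatively compact, so it lies in the zero section. For every $x\in\sigma^{-1}(x')$, the pair $(d\sigma_x^*\xi,\xi)$ lies in $\Gamma$. Hence $d\sigma_x^*\xi=0$ for all such $x$. Now take a smooth germ of a curve through $x'$ whose tangent vector is not annihilated by $\xi$, and whose generic point lies in $\sigma(X^0)$. It lifts to $X$, because $\sigma$ is proper. At the lift $x$ of $x'$ we get $d\sigma_x^*\xi\ne0$, a contradiction.

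Thus $T'=T^*X'$. The first step now applies to $\sigma^{-1}$ as well. So $\sigma$ is an isomorphism, and so is $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $Y$ is quasi-projective. Proposition \ref{key} provides a symplectic birational map $T^*X\dashrightarrow T^*Y$, and by Lemma \ref{extend} it is an isomorphism.
\end{proof}

We end with an application. A variety $Z$ is called $\mathbb A^1$-uniruled if there is a dominant morphism $V\times\mathbb A^1\to Z$ which is nonconstant on the general line. The first step of the proof below is the cancellation argument of Iitaka and Fujita \cite{IF}.

\begin{cor}\label{iso}
In the situation of Theorem \ref{main}, suppose that $X$ admits a proper surjective morphism onto a variety $Z$ which is not $\mathbb A^1$-uniruled (possibly a point). Then $X\cong Y$.
\end{cor}

\begin{proof}
The composition $T^*Y\cong T^*X\to Z$ is constant on the fibers of $T^*Y\to Y$, so it factors through $Y$. Then $u:X\to T^*X\cong T^*Y\to Y$ is a morphism over $Z$. It is affine and proper, hence finite, and it is surjective since $\dim X=\dim Y$. For general $z\in Z$, the fibers $X_z,Y_z$ are compact complex manifolds, and $T^*X|_{X_z}\cong T^*Y|_{Y_z}$. So $u:X_z\to Y_z$ is a homotopy equivalence, and it has degree one. Thus $u$ is finite and birational, hence an isomorphism.
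\end{proof}

Every smooth curve other than $\mathbb A^1$ satisfies the hypothesis of the corollary. So the theorem of Berest and Wilson holds for all smooth curves.

\begin{remark}\label{sharp}
Let $E=\OO^2\oplus\OO(1)$ on $\mathbb P^1$, and put $X=\mathbb P(E)$, $Y=\mathbb P(E^\vee)$. These threefolds are not isomorphic, because $\deg E\not\equiv\deg E^\vee$ modulo $3$. By the proof of Corollary \ref{iso}, their cotangent bundles are not isomorphic either. However, the fiberwise Radon transform, with kernel the direct image of the structure sheaf of the complement of the incidence divisor, is an equivalence of derived categories of $D$-modules (see \cite{Ma}). For a non-integral twist along the fibers, the Radon transform is an exact equivalence between categories of suitably twisted $D$-modules (see \cite{DE}). So Theorem \ref{main} extends neither to derived equivalences nor to twisted differential operators.
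\end{remark}

\end{document}
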